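\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
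\newcommand{\bF}{\mathbf{F}}
\newcommand{\bV}{\mathbf{V}}

\begin{document}
\title[Essential dimension of group schemes]
{Essential dimension of group schemes\\in prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, to within $1$, the essential dimension at $p$ of every affine group scheme $G$ of finite type over a field $F$ of characteristic $p>0$. Namely,
\[ e(G)\leqslant \ed_F(G;p)\leqslant e(G)+1, \]
where the integer $e(G)$ is read off from the action of $G$ on a flag variety. For smooth finite groups $e(G)=0$, and this is the bound of Reichstein and Vistoli. We find the exact value for group schemes of height one, and for finite commutative group schemes over a perfect field.
\end{abstract}

\subjclass[2020]{20G15, 14G17, 14L15}
\keywords{Essential dimension, versal torsor, finite group scheme, flag variety}

\maketitle

\section{Introduction}

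By an algebraic group over a field $F$ we mean an affine group scheme $G$ of finite type, which need not be smooth. Given a $G$-torsor $\tau$ over a field $K\supset F$, one writes $\ed_F(\tau)$ for the least transcendence degree over $F$ of an intermediate field to which $\tau$ descends. A field is $p$-closed if all of its finite extensions have $p$-power degree. The essential dimension of $G$ at the prime $p$, written $\ed_F(G;p)$, is the largest value taken by $\ed_F(\tau)$ on torsors over $p$-closed fields. General background can be found in~\cite{merkurjev}.

Away from characteristic $p$, this number is often computed by linear representations. For a finite $p$-group over a field with a primitive $p$-th root of unity, Karpenko and Merkurjev~\cite{km} identified it with the least dimension of a faithful representation. Their theorem has been carried over to various extensions of finite groups by tori~\cite{lmmr,rs-tori} and to finite gerbes~\cite{yang}.

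From now on $F$ has characteristic $p>0$. Reichstein and Vistoli~\cite{rv} proved that if $G$ is finite and smooth, then $\ed_F(G;p)$ is $1$ when $p$ divides $|G|$ and $0$ when it does not. For constant $p$-groups their upper bound persists over all large fields~\cite[Lemma 9.1]{rs-spec}, and Shukla~\cite{shukla} has made it quantitative for cyclic $p$-groups. Among groups of positive dimension, $\mathrm{PGL}_n$ was recently settled by Baek~\cite{baek}. For non-smooth groups the basic estimates are those of Tossici and Vistoli~\cite[Theorems 1.2 and 1.4]{tv}:
\begin{equation}\label{e.tv}
\ed_F(G;p)\geqslant \delta(G):=\dim\Lie(G)-\dim(G)
\end{equation}
for every $G$, and $\ed_F(G;p)\leqslant n$ if $G$ is trigonalizable of order $p^n$. In particular, \eqref{e.tv} is an equality for trigonalizable groups of height $\leqslant 1$, i.e., those killed by Frobenius.

The purpose of this paper is to remove both hypotheses, smoothness and finiteness, from the theorem of Reichstein and Vistoli. Choose a faithful representation $G\subset \GL(W)$, and let $\Fl=\Fl(W)$ be the variety of complete flags in $W$. Consider the equidimensional $G$-invariant closed subschemes of $\Fl$ whose class in the Chow group $\CH(\Fl)$ is not divisible by $p$; one of them is $\Fl$ itself. Let $d$ be the least dimension of such a subscheme. Let $X$ be one of dimension $d$ which is minimal under inclusion, and let $G_x$ be the scheme-theoretic stabilizer of a generic point $x$ of $X$. Set
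\[ e(G)=\dim(X)+\dim\Lie(G_x)-\dim(G). \]
We will see in Section~\ref{s.application} that $e(G)$ does not depend on $W$ or $X$.

\begin{theorem}\label{t.main}
Let $G$ be an arbitrary algebraic group over a field $F$ of characteristic $p>0$. Then
\[ \ed_F(G;p)=e(G)+\varepsilon(G),\qquad\text{where }\varepsilon(G)\in\{0,1\}. \]
If $G$ has height one, then $\varepsilon(G)=0$.
\end{theorem}

If $G$ is a constant finite group, then $X$ is the orbit of a flag fixed by a Sylow $p$-subgroup, and $e(G)=0$. Thus both values of $\varepsilon(G)$ occur.

Our second theorem makes the formula explicit for finite group schemes with nilpotent identity component. The essential dimension at $p$ is not affected by passing to a $p$-closure of $F$, or to an open subgroup of index prime to $p$; cf.~\cite[Lemma 4.1]{mr}. So the assumptions below that $F$ is $p$-closed and $|G|$ is a power of $p$ cause no loss of generality.

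\begin{theorem}\label{t.finite}
Let $F$ be a $p$-closed field of characteristic $p$, and $G$ be a finite group scheme of $p$-power order over $F$ such that $G^0$ is nilpotent. Let $C\simeq\mu_p^r$ be the largest central subgroup of this form. Let $V$ be a representation of $G$ of least dimension on which $C$ acts faithfully, and $H$ be the stabilizer of the generic point of $V$. Then
\[ \ed_F(G;p)=\dim(V)+\dim\Lie(H)+\varepsilon(G). \]
Moreover:

{\rm (a)} If $H$ has height $\leqslant 1$, then $\varepsilon(G)=0$.

{\rm (b)} If $H$ is smooth and non-trivial, then $\varepsilon(G)=1$.

{\rm (c)} If $G$ is commutative and $F$ is perfect, then $H$ is the unipotent part of $G$. In this case $\varepsilon(G)=1$ if and only if $H\neq 1$ and the kernel of Frobenius on $H$ is contained in the image of Verschiebung.
\end{theorem}

When $G$ is smooth, $V=0$ and $H=G$, and we recover the theorem of~\cite{rv}. In general $\ed_F(G;p)$ can be far from $\delta(G)$. For example, let $p$ be odd and let $G$ be the group of height one attached to the Heisenberg Lie algebra with $[x_i,y_i]=z$, $x_i^{[p]}=y_i^{[p]}=0$ for $1\leqslant i\leqslant n$, and $z^{[p]}=z$. Here $V=F[u_1,\dots,u_n]/(u_1^p,\dots,u_n^p)$, and $u_1\cdots u_n$ has trivial stabilizer. Theorem~\ref{t.finite} gives $\ed_F(G\times\alpha_p^s;p)=p^n+s$, whereas $\delta(G\times\alpha_p^s)=2n+1+s$.

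We do not have a rule which decides between the two values of $\varepsilon(G)$ for every $G$. Proposition~\ref{p.reduction} reduces this question to trigonalizable groups.

Several earlier ideas enter the proof of Theorem~\ref{t.main}. The use of cycles of least dimension which are non-zero modulo $p$ is modelled on the computation of canonical $p$-dimension in~\cite{km-can}. We specialize along a chain of divisors, as in the going down argument of Koll\'ar and Szab\'o~\cite{ks}. We then climb back by a variant of the versality criterion of Duncan and Reichstein~\cite[Theorem 8.3]{dr}, which also underlies~\cite{rv}.

\section{Versality}\label{s.versality}

If $G$ is not smooth, then its action on a scheme $Z$ need not pass to $Z_{\rm red}$ or to the normalization. For this reason we work with the stacks $\cZ=[Z/G]$. These are taken to be quasi-projective over $BG$, and maps between them are maps over $BG$. We call $\dim(Z)$ the \emph{relative dimension} of $\cZ$. The fiber of $\cZ\to BG$ over a torsor $\tau$ is the twist ${}^\tau Z$.

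Put $Q=\GL(W)/G$. Then $Q\to BG$ is a $\GL(W)$-torsor. Components, normalizations, divisors and degrees of maps can be computed on the scheme $\cZ\times_{BG}Q$, which is acted on by the smooth connected group $\GL(W)$. In particular, let $\gamma$ be the $G$-torsor at the generic point of $Q$. If $\cZ$ is integral, then so is ${}^\gamma Z$.

An integral stack $\cX$ has a dense open substack which is a gerbe over an integral scheme~\cite[Tag 06RC]{stacks}. The generic fiber $\cS\to\Spec(E)$ is the \emph{generic gerbe} of $\cX$. Every morphism to $\cS$ is flat. We will call a dominant rational map $\cV\dashrightarrow\cX$ of integral stacks \emph{$p$-versal} if it is generically smooth, and every object of $\cS$ over a $p$-closed field lifts to every dense open substack of $\cV$. We will use two facts.

\smallskip
(i) A $p$-closed field $K$ is large~\cite{jarden}. This means that the $K$-points of a smooth connected $K$-variety are dense as soon as there is one. Equivalently, a $K$-scheme of finite type with a $K((t))$-point has a $K$-point~\cite[Proposition 1.1]{pop}.

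\smallskip
(ii) A scheme over a $p$-closed field with a zero-cycle of degree prime to $p$ has a rational point. Hence a dominant generically finite map of degree prime to $p$ between integral stacks, being generically \'etale, is $p$-versal.

\begin{proposition}\label{p.up}
Let $f\colon\cV\to\cX$ be a morphism of integral stacks, with $\cV$ normal. If the restriction of $f$ to some prime divisor $\cD\subset\cV$ is $p$-versal, then $f$ is $p$-versal.
\end{proposition}

\begin{proof}
After shrinking $\cV$ around the generic point of $\cD$, we may assume that $\cD$ is a Cartier divisor, smooth over $\cX$. Let $\zeta\in\cS(K)$, with $K$ $p$-closed. The fiber $\cD_\zeta$ is a smooth Cartier divisor in $\cV_\zeta$, and it has a $K$-point. Thus $\cV_\zeta$ has a smooth $K$-point; in particular, $f$ is generically smooth. By flatness, a dense open substack of $\cV$ pulls back to a dense open subset of $\cV_\zeta$. This subset has a $K$-point by (i).
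\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

The argument rests on Lemmas~\ref{l.cycles} and~\ref{l.unipotent}, whose proofs are postponed to Sections~\ref{s.cycles} and~\ref{s.unipotent}.

Let $[Z/G]$ be integral and projective over $BG$, of relative dimension $m$. We call it \emph{indivisible} if it carries line bundles $L_1,\dots,L_m$ whose intersection number on $Z$ is prime to $p$. Intersection numbers are not changed by twisting.

The ring $\CH(\Fl)$ is generated by the classes of the tautological line bundles, which are $G$-linearized, and its intersection pairing is perfect. So an integral closed substack $[Z/G]\subset[\Fl/G]$ is indivisible whenever the class of $Z$ is non-zero modulo $p$. Twisting by $\gamma$ shows that the class of an equidimensional invariant subscheme $Z$ is an integer combination of the classes coming from the reduced irreducible components of $[Z/G]$. Therefore the admissible choices of $\cX=[X/G]$ are exactly the integral closed substacks of relative dimension $d$ with non-zero class modulo $p$. We call them \emph{minimal substacks}.

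\begin{lemma}\label{l.cycles}
Let $\cZ$ be indivisible of relative dimension $m$, and let $f\colon\cZ\dashrightarrow[\Fl/G]$ be a rational map. Then $m\geqslant d$. If $m=d$, then the closure of the image of $f$ is a minimal substack, and $\cZ$ has degree prime to $p$ over it.
\end{lemma}

\begin{lemma}\label{l.unipotent}
Let $U$ be a unipotent algebraic group over $F$, and let $A$ be a central subgroup, possibly trivial, which embeds in $\Ga$. Then $\ed_F(U;p)\leqslant\delta(U/A)+1$.
\end{lemma}

Fix a minimal substack $\cX=[X/G]$, with generic gerbe $\cS\to\Spec(E)$. We first describe $\cS$. The group $G_x$ lies in the Borel subgroup of $\GL(W)$ fixing the flag $x$. So it is an extension of a diagonalizable group $D$ by a unipotent group $U$, and each of its characters comes from a product of tautological line bundles. A line bundle on $\cS$ with trivial character is trivial. Decomposing the character group of $D$ into cyclic factors, we thus obtain a morphism $\cS\to BD$ inducing $G_x\to D$.

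The fiber of this morphism over a point $\Spec(E')\to BD$, with $E'\supset E$ a field, is a gerbe on which $W$ has a flag with trivial graded pieces. The usual central series of the unitriangular group presents this fiber as a tower of gerbes banded by subgroups $A\subset\Ga$. Since $\Ga/A$ is trivial or isomorphic to $\Ga$, we have $H^2(E',A)=0$. Hence the fiber is $BU'$ for a form $U'$ of $U$. In particular, $\cS\simeq BS$ for a trigonalizable $E$-group $S$, which is a form of $G_x$.

\begin{proposition}\label{p.reduction}
$\ed_F(G;p)=\trdeg(E/F)+\ed_E(S;p)$.
\end{proposition}

\begin{proof}
Let $\tau$ be a $G$-torsor over a $p$-closed field $K$. Some product of $d$ very ample classes on ${}^\tau\Fl\simeq\Fl_K$ has degree prime to $p$ on ${}^\tau X$. Since $K$ is infinite, we may cut by general divisors in these classes. By (ii),
\begin{equation}\label{e.dense}
\text{every dense open subset of ${}^\tau X$ has a $K$-point.}
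\end{equation}
Let $T=\cX\times_{BG}Q$. This integral scheme is the frame bundle of $W$ over $\cX$.

\smallskip
\emph{The upper bound.} The generic point of $T$ is an object of $\cS$. After a finite extension of degree prime to $p$, it descends to a field of transcendence degree $\leqslant\ed_E(S;p)$ over $E$. Spreading out, we find a dense open $T_0\subset T$, a finite flat cover $T'\to T_0$ of degree prime to $p$, and a factorization $T'\to Y\to\cX$, where $Y$ is an $F$-scheme of finite type with
\[ \dim(Y)\leqslant\trdeg(E/F)+\ed_E(S;p). \]
The fiber of $T\to BG$ over $\tau$ is a $\GL(W)$-torsor over ${}^\tau X$. So \eqref{e.dense} shows that $\tau$ lifts to $T_0$. It then lifts to $T'$, and hence to $Y$. Thus $\ed_F(\tau)\leqslant\dim(Y)$.

\smallskip
\emph{The lower bound.} On $\cX$ the bundle $W^{\oplus\dim(W)}$ has a complete flag of subbundles. Denote their total spaces by
\[ \cX=\cV_0\subset\cV_1\subset\dots\subset\cV_N, \]
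and note that $T$ is open in $\cV_N$.

We claim that if $\cV$ is integral and generically finite of degree prime to $p$ over $\cV_i$, then \emph{every} rational map $f\colon\cV\dashrightarrow\cX$ over $BG$ is dominant and $p$-versal. We may replace $\cV$ by the normalization of $\cV_i$ in $\cV$, and we argue by induction on $i$.

If $i=0$, then $\cV$ is indivisible of relative dimension $d$, and the claim follows from Lemma~\ref{l.cycles} and (ii). Let $i>0$. The stack $\cV_i$ is regular at the generic point of the divisor $\cV_{i-1}$. The degree of $\cV\to\cV_i$ is the sum of the degrees of the prime divisors over $\cV_{i-1}$, weighted by their ramification indices. So one of these divisors, $\cD$, has degree prime to $p$ over $\cV_{i-1}$. As $\cV$ is normal and $\cX\to BG$ is projective, $f$ is defined at the generic point of $\cD$. Its restriction to $\cD$ is dominant and $p$-versal by induction. Proposition~\ref{p.up} now proves the claim.

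Consider the $G$-torsor given by $T\to BG$ over a $p$-closure $K$ of $F(T)$. It descends to a subfield $K_0$ with $\trdeg(K_0/F)\leqslant\ed_F(G;p)$. We may take $K_0$ algebraically closed in $K$, so that $K_0$ is $p$-closed. By \eqref{e.dense} the descended torsor lifts to $\cX(K_0)$. Spreading out gives maps of integral stacks over $BG$,
\[ \cV\longrightarrow Y\longrightarrow\cX, \]
where $\cV$ has degree prime to $p$ over $T$, and $Y$ is a scheme of dimension $\leqslant\ed_F(G;p)$. By the claim, the composite is $p$-versal. So every $S$-torsor over a $p$-closed field lifts to the $E$-scheme $Y\times_\cX\cS$, and
\[ \ed_E(S;p)\leqslant\dim(Y\times_\cX\cS)=\dim(Y)-\trdeg(E/F). \qedhere \]
\end{proof}

We can now finish the proof of Theorem~\ref{t.main}. Computing $\dim(\cX)$ in two ways gives $\trdeg(E/F)-\dim(S)=d-\dim(G)$. Hence $e(G)=\trdeg(E/F)+\delta(S)$, and by Proposition~\ref{p.reduction},
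\begin{equation}\label{e.epsilon}
\varepsilon(G):=\ed_F(G;p)-e(G)=\ed_E(S;p)-\delta(S).
\end{equation}
This is non-negative by \eqref{e.tv}.

By Kummer theory, a $D$-torsor over a $p$-closed extension of $E$ descends to a field $E'$ with $\trdeg(E'/E)\leqslant\delta(D)$. An $S$-torsor inducing it comes from the corresponding fiber $BU'$. Moreover, $\delta(S)=\delta(D)+\delta(U)$, because $S$ becomes a semidirect product $U\rtimes D$ over an algebraically closed field~\cite[IV, \S2, 3.5]{dg}. Consequently
\begin{equation}\label{e.fibers}
\varepsilon(G)\leqslant\max\,\bigl(\ed_{E'}(U';p)-\delta(U')\bigr),
\end{equation}
where the maximum is over the fibers of $\cS\to BD$. The right hand side is at most $1$ by Lemma~\ref{l.unipotent} with $A=1$. It is $0$ if $U$ has height $\leqslant1$, since \eqref{e.tv} is then an equality for $U'$. This applies when $G$ has height one. \qed

\section{Proof of Lemma~\ref{l.cycles}}\label{s.cycles}

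Replacing $\cZ=[Z/G]$ by the closure of the graph of $f$, we may assume that $f$ is a morphism. We will show by induction on $m$ that if $m\leqslant d$, then $f_*[{}^\gamma Z]$ is non-zero modulo $p$. This is enough. Indeed, ${}^\gamma Z$ is integral, so its image then has dimension $m$ and non-zero class modulo $p$, and $f$ has degree prime to $p$ onto it. The image is the twist of an invariant subscheme of $\Fl$, so $m=d$.

The case $m=0$ is clear. Let $m>0$, and let $L$ be a line bundle on $\cZ$. The geometric generic stabilizer $\Gamma$ of $\cZ$ lies in the Borel subgroup $B\subset\GL(W)$ fixing the flag given by $f$. Write $B_u$ for the unipotent radical of $B$. The character of $\Gamma$ on $L$ is trivial on $\Gamma\cap B_u$, and so extends to the torus $B/B_u$. Thus there is a product $L'$ of powers of tautological line bundles such that $\Gamma$ acts trivially on $L\otimes f^*L'^{-1}$. This bundle is then trivial on the generic gerbe, and hence on a dense open substack of $\cZ$.

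The divisor of the resulting rational section on ${}^\gamma Z$ is supported on the twist of the complement. Therefore
\[ \bigl(c_1(L)-c_1(f^*L')\bigr)\cap[{}^\gamma Z]=\sum_j a_j\,[{}^\gamma Z_j], \]
where $a_j\in\ZZ$ and the $[Z_j/G]\subset\cZ$ are integral closed substacks of relative dimension $m-1<d$. By induction none of them is indivisible. So replacing $L$ by $f^*L'$ in an intersection number of line bundles on $\cZ$ does not change that number modulo $p$.

Choose $L_1,\dots,L_m$ with intersection number prime to $p$, and replace them one at a time. We find that $c_1(L_1')\cdots c_1(L_m')$ has degree prime to $p$ on $f_*[{}^\gamma Z]$, as required. \qed

\smallskip
We note a consequence for later use. Suppose that $W=\bigoplus W_j$ as a representation, so that $\prod\Fl(W_j)\subset\Fl(W)$. Over the generic gerbe of $\cX$, the flag in $W$ cuts out a complete flag in each $W_j$. Applying Lemma~\ref{l.cycles} to the resulting rational map, we see that
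\begin{equation}\label{e.sum}
\text{some minimal substack is contained in }\Bigl[\prod\Fl(W_j)\big/G\Bigr].
\end{equation}

\section{Proof of Lemma~\ref{l.unipotent}}\label{s.unipotent}

Let $\pi\colon P\to Y$ be a $U$-torsor with $P$ smooth over $F$ and $Y$ irreducible. The kernel of $d\pi$ is $\Lie(U)$, so
\begin{equation}\label{e.rank}
\operatorname{rank}(d\pi)=\dim(Y)-\delta(U).
\end{equation}
Over $\overline F$, by repeatedly cutting $Y$ with hypersurfaces transverse to $\pi$, we can arrange that $\dim(Y)=\delta(U)$. As $P/A$ is smooth by faithfully flat descent, \eqref{e.rank} for $\bar U=U/A$ gives $\delta(\bar U)\leqslant\delta(U)$.

Fix a $p$-closed field $K\supset F$, and let $L=K((t))$ with its $t$-adic absolute value. A \emph{presentation} of a $U$-torsor $\tau$ over $L$ consists of
\begin{itemize}
\item a $U$-torsor $P\to Y$, with $Y$ affine and integral and $P$ smooth over $F$,
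\item a function $h\in F[Y]$ and a point $\eta\in{}^\tau P(L)$ such that $|h(\eta)|>1$.
\end{itemize}
Its dimension is $\dim(Y)$. Every analytic neighborhood of $\eta$ is Zariski dense in the component of ${}^\tau P$ containing $\eta$. So we may shrink $Y$ at the cost of moving $\eta$ slightly.

We will prove the following statement.

\smallskip
$(*)$ \emph{If every $\bar U$-torsor over $L$ has a presentation of dimension $\delta(\bar U)+1$, then every $U$-torsor over $L$ has a presentation of that same dimension.}

\smallskip
The lemma follows from $(*)$. For the trivial group, take $Y=\mathbb{A}^1$ with coordinate $h$, and $\eta=t^{-1}$. The dimension of a presentation can be increased by multiplying by an affine space. A unipotent group has a central series whose quotients embed in $\Ga$, so induction along such a series shows that the hypothesis of $(*)$ always holds. Finally, suppose that $\tau$ is defined over $K$. Then ${}^\tau P$ has an $L$-point, hence a $K$-point by (i), and $\ed_F(\tau)\leqslant\dim(Y)=\delta(\bar U)+1$.

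To prove $(*)$, let $\tau$ be a $U$-torsor over $L$. Choose a presentation $(\bar P\to Y,h,\eta)$ of dimension $\delta(\bar U)+1$ of the induced $\bar U$-torsor. Since $Y$ is affine, $H^2(Y,A)=0$, and $\bar P$ lifts to a $U$-torsor. If $A=1$ or $A=\Ga$, any lift gives a presentation of $\tau$. Otherwise $A$ is the kernel of a monic additive polynomial $\phi$, whose degree $q>1$ is a power of $p$.

\smallskip
\emph{Step 1. We may assume that there is an $s\in F[Y]$ such that $ds$ vanishes nowhere on $\bar P$ and $s(\eta)\in L^q$.}

Let $k=F(Y)$, let $\Spec(R)$ be the generic fiber of $\bar P$, and let $\mathfrak a$ be the $k$-space of $\bar U$-invariant $F$-derivations of $R$. It is closed under $p$-th powers, and $\mathfrak a\otimes_kR=\Der_F(R)$ by descent. By \eqref{e.rank}, the restriction map $\mathfrak a\to\Der_F(k)$ has rank one. Its kernel is the Lie algebra of a form of $\bar U$, and so consists of nilpotent derivations.

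Choose $z\in k$ not killed by $\mathfrak a$, and $\theta\in\mathfrak a$ with $\theta(z)=z$. Then $\theta^p-\theta$ kills $z$, hence kills $k$, hence is nilpotent. After replacing $\theta$ by $\theta^{p^n}$ for large $n$, we have $\theta^p=\theta$. Let $R'$ and $k'$ be the kernels of $\theta$ on $R$ and on $k$. Decomposing into eigenspaces gives
\[ R=\bigoplus_{i=0}^{p-1}z^iR'=R'\otimes_{k'}k. \]
So the torsor descends to $\Spec(R')\to\Spec(k')$. By faithful flatness, $R'$ is again a localization of a smooth $F$-algebra. Since $R$ is obtained from $R'$ by adjoining a $p$-th root of $z^p$, the Jacobian criterion shows that $d(z^p)\in\Omega_{R'/F}$ vanishes nowhere.

We can therefore repeat the construction with $z^p$ in place of $z$. After $\log_pq$ steps the torsor has descended to a subfield containing $k^q$, and $s=z^q$ has nowhere vanishing differential on the new total space. Spread this out, shrinking $Y$ and moving $\eta$ if necessary. Then replace $h$ by $h^q$ and $\eta$ by its image. This completes Step 1.

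\smallskip
\emph{Step 2. Choice of the lift.}

Let $P_0\to Y$ be any lift of $\bar P$ to a $U$-torsor. The $A$-torsor ${}^\tau P_0\to{}^\tau\bar P$ has affine base, so it is given by an equation $\phi(y)=c$, with $c$ a regular function on ${}^\tau\bar P$. For $N\geqslant1$, let $P_N$ be the twist of $P_0$ by the $A$-torsor $\phi(y)=h^{qN}s$ over $Y$. Then ${}^\tau P_N$ is given by
\begin{equation}\label{e.lift}
\phi(y)=c+h^{qN}s.
\end{equation}
Write $s(\eta)=b^q$ with $b\in L$. By the implicit function theorem there is an analytic arc $u\mapsto\eta(u)$ in ${}^\tau\bar P$, defined on a small closed disc, with $\eta(0)=\eta$ and $s(\eta(u))=b^q+u$. We regard $h$ and $c$ as power series in $u$. After shrinking the disc, $h$ is invertible and $h^{-1}$ has Gauss norm $<1$. Substituting $y=h^Nb$ turns \eqref{e.lift} into
\[ u=h^{-qN}\bigl(\phi(h^Nb)-(h^Nb)^q-c\bigr). \]
Since $\phi$ is monic of degree $q$, the Gauss norm of the right hand side tends to $0$ as $N\to\infty$. For large $N$ the right hand side is a contraction of the disc, so the equation has a solution.

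We obtain an $L$-point of ${}^\tau P_N$ at which $|h|>1$. It is a smooth point for large $N$, because the derivative of $c+h^{qN}s$ along the arc is $c'(u)+h^{qN}\neq0$. The smooth locus of $P_N$ is the preimage of an open subset of $Y$. Restricting to an affine open neighborhood of the image of our point in this subset gives a presentation of $\tau$. This proves $(*)$. \qed

\section{Proof of Theorem~\ref{t.finite}}\label{s.finite}

We will need one more lemma, proved in Section~\ref{s.lower}.

\begin{lemma}\label{l.lower}
Let $U\neq1$ be a finite commutative unipotent group scheme over an algebraically closed field $k$ of characteristic $p$. If the kernel of Frobenius on $U$ lies in the image of Verschiebung, then $\ed_k(\mu_p^r\times U;p)>r+\delta(U)$ for every $r\geqslant0$.
\end{lemma}

First we check that every irreducible representation $I$ of $G$ has $p$-power dimension. Over $\overline F$ the group $G$ has a subnormal series with quotients of order $p$. Let $N$ be normal of index $p$, and let $I'\subset I$ be an irreducible $N$-submodule. Then $\Ind_N^GI'\subset I\otimes\overline F[G/N]$, and all composition factors of the latter have dimension $\dim(I)$. So $\dim(I)$ divides $p\dim(I')$, and we conclude by induction. To pass to $F$, use the same argument with restriction of scalars along a finite extension, whose degree is a power of $p$.

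For a character $\chi$ of $C$, let $n(\chi)$ be the least dimension of a non-zero representation of $G$ on which $C$ acts by $\chi$. By the above, it is also the greatest common divisor of these dimensions. By minimality, $V=V_1\oplus\dots\oplus V_r$, where $V_i$ is irreducible of weight $\chi_i$ and dimension $n(\chi_i)$, and $\chi_1,\dots,\chi_r$ is a basis of the character group $C^*$ minimizing $\sum n(\chi_i)$.

Next we show that $d\geqslant\dim(V)-r$. Let $\sigma$ be a generic $G/C$-torsor, defined over a field $K$, and let $\beta\colon C^*\to\Br(K)$ be the obstruction to lifting it to $G$. We use two theorems, both valid in every characteristic. First, $\ind\beta(\chi)=n(\chi)$; see~\cite[Theorem 4.4 and Remark 4.5]{km} and~\cite[Theorem 6.1]{merkurjev}. Second, the canonical $p$-dimension of a finite $p$-torsion subgroup of $\Br(K)$ is the minimum of $\sum(\ind(a_i)-1)$ over its bases $(a_i)$; see~\cite[Theorem 2.1]{km}. Together they imply that some $p$-closed splitting field $K'$ of $\beta(C^*)$ contains no splitting field of transcendence degree $<\dim(V)-r$ over $K$.

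By \eqref{e.sum} we may take $X\subset\prod\Fl(W_\chi)$, where the $W_\chi$ are the weight spaces of $C$. Then $C$ acts trivially on $X$, and we can form ${}^\sigma X$. Since $\sigma$ lifts to $G$ over $K'$, this scheme has a $K'$-point by \eqref{e.dense}. The residue field of the point splits $\beta(\chi)$ for every weight $\chi$ of $W$, and these weights generate $C^*$. Hence $d\geqslant\dim(V)-r$.

Since $G^0$ is nilpotent, the largest subgroup $M$ of multiplicative type in its center has unipotent quotient $G^0/M$; see~\cite[IV, \S4, no.~1]{dg}. The group $M$ is normal in $G$, and $G/M$ is unipotent. The kernel of $M$ on $V$ is also normal. The component group of $G$ and the Galois group of $F$ together act on the characters of this kernel through a $p$-group. If the kernel were non-trivial, it would therefore contain a $\mu_p$ central in $G$, contrary to the choice of $V$. So $M$ acts faithfully, hence generically freely, on $V$. It follows that $H$ is unipotent.

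Now consider $\cZ=[\prod\PP(V_i)/G]$, which is indivisible of relative dimension $\dim(V)-r$. Its generic stabilizer acts on the $r$ tautological line bundles with kernel $H$. A non-zero vector bundle on the generic gerbe has non-zero invariants under this kernel, and these invariants are a sum of line bundles. Thus $W$ has a complete flag over the generic gerbe, and we obtain a rational map $\cZ\dashrightarrow[\Fl/G]$.

By Lemma~\ref{l.cycles}, $d=\dim(V)-r$, and $\cZ$ has degree prime to $p$ over a minimal substack, which we take as $\cX$. The generic stabilizer of $\cZ$ then has index prime to $p$ in $G_x$. The two are equal, as $|G|$ is a power of $p$. Thus $G_x$ has unipotent part $H$, and $G_x/H\subset\Gm^r$ contains $C=\mu_p^r$. We conclude that
\[ \delta(G_x)=r+\dim\Lie(H)\quad\text{and}\quad e(G)=\dim(V)+\dim\Lie(H). \]
This proves the formula, and (a) follows from \eqref{e.fibers}.

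The essential dimension at $p$ of a finite group scheme does not increase under extension of the base field or passage to a subgroup. In case (b), $G_x$ geometrically contains $\mu_p^r\times\ZZ/p\ZZ$, so $\varepsilon(G)=1$ by \eqref{e.epsilon} and Lemma~\ref{l.lower}.

In case (c), $G=M\times U$ with $U$ unipotent. As $U$ acts trivially on each $V_i$, we have $H=U$ and $G_x\supset\mu_p^r\times U$. If the condition in (c) holds, then $\varepsilon(G)=1$ by \eqref{e.epsilon} and Lemma~\ref{l.lower}. If $U=1$, then (a) applies.

For the remaining case, let $\mathsf M$ be the contravariant Dieudonn\'e module of $U$, with operators $\bF$ and $\bV$; see~\cite[V, \S1]{dg}. The Lie algebra of $U$ has dimension equal to the length of $\mathsf M/\bF\mathsf M$, which is the length of $\ker\bF$. Apply this also to the image of Verschiebung, whose module is $\bV\mathsf M$ up to a Frobenius twist. We see that the kernel of Frobenius lies in that image if and only if
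\begin{equation}\label{e.dieudonne}
\ker\bF\subset\bV\mathsf M.
\end{equation}
Suppose that \eqref{e.dieudonne} fails. The $\bF$-nilpotent direct summand of $\mathsf M/\bV\mathsf M$ is a sum of cyclic modules, and $\ker\bF$ has non-zero image in one of them. This cyclic quotient of $\mathsf M$ corresponds to a subgroup $A\simeq\alpha_{p^n}$ with $\delta(U/A)<\delta(U)$. By Lemma~\ref{l.unipotent},
\[ \ed_F(G;p)\leqslant\ed_F(M;p)+\ed_F(U;p)\leqslant\dim(V)+\delta(U), \]
so $\varepsilon(G)=0$. \qed

\section{Proof of Lemma~\ref{l.lower}}\label{s.lower}

Suppose first that $U$ is smooth. We may then assume that $U=\ZZ/p\ZZ$. A torsor under $\mu_p^r\times U$ is given by Kummer classes $b_1,\dots,b_r$ and an Artin--Schreier class $a$. It determines, up to isomorphism, the form
\[ \sum_{0\leqslant i_1,\dots,i_r<p}b_1^{i_1}\cdots b_r^{i_r}\,N_a(x_{i_1,\dots,i_r}) \]
of degree $p$ in $p^{r+1}$ variables, where $N_a$ is the norm form of the Artin--Schreier algebra. This form is anisotropic over every extension of $k(a)((b_1))\cdots((b_r))$ of degree prime to $p$, since its non-zero summands have distinct valuations modulo $p$. By the Tsen--Lang theorem it cannot descend to a field of transcendence degree $\leqslant r$ over $k$. This settles the smooth case.

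Otherwise we replace $U$ by $U^0$. Then $G=\mu_p^r\times U$ is infinitesimal. Put $m=\delta(G)$, and assume for contradiction that $\ed_k(G;p)\leqslant m$.

\smallskip
\emph{Step 1. A valued field with a $G$-action.}

Take a generically free representation with coordinates $t_1,\dots,t_N$ such that the span of $t_1,\dots,t_i$ is invariant for each $i$. Give $L_0=k(t_1,\dots,t_N)$ the absolute value, trivial on $k$, for which $|t_1|<\dots<|t_N|$ are multiplicatively independent. Let $\rho\colon L_0\to L_0\otimes k[G]$ be the coaction, and let $\|\cdot\|$ be the maximum norm with respect to a $k$-basis of $k[G]$. For each $x\neq0$ there is a character $\chi$ of $G$ such that
\begin{equation}\label{e.small}
\|\rho(x)-x\otimes\chi\|<|x|.
\end{equation}
Indeed, this holds for the $t_i$, and it is preserved by products, inverses, and sums of terms with distinct absolute values.

Let $K_0=L_0^G$. By assumption, there is a finite extension $K'/K_0$ of degree prime to $p$ such that the torsor $L'=L_0\otimes_{K_0}K'$ over $K'$ descends to a torsor $L/K$, with $K$ finitely generated of transcendence degree $\leqslant m$. As $L_0/K_0$ is purely inseparable, $L'$ and $L$ are fields. Extend the absolute value to $K'$ with ramification index prime to $p$, and then to $L'$.

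We have $L_0^q\subset K_0$ for some power $q$ of $p$, and the ramification index of $L_0/L_0^q$ equals its degree. So the same is true of $L_0/K_0$. Hence $L_0$ has a $K_0$-basis whose absolute values are distinct modulo $|K_0^\times|$. They remain distinct modulo $|K'^\times|$, and therefore \eqref{e.small} holds on $L'$, and on $L$.

Since $G$ acts freely, $\Lie(G)\otimes L$ embeds in $\Der_k(L)$. Thus $\trdeg(L/k)=m$, this embedding is an isomorphism, and $K\subset L^p$. By Abhyankar's inequality for $L'/L$ and for $L/k$, the group $|L^\times|$ is free of rank $m$.

\smallskip
\emph{Step 2. Approximation by invariants.}

Let $\bar U$ be the quotient of $U$ with Dieudonn\'e module $\ker\bF$. The quotient $\bar G=\mu_p^r\times\bar U$ of $G$ has height one and order $p^m$. So the corresponding subfield of $L$ is $L_1=K^{1/p}$, and $\Der_k(L_1)=\Lie(\bar G)\otimes L_1$.

Choose $u_1,\dots,u_m\in L_1$ whose absolute values form a basis of $|L_1^\times|$. The monomials in the $u_i$ with exponents in $\{0,\dots,p-1\}$ are an orthogonal basis of $L_1$ over $K=L_1^p$. Norm $\Omega_{L_1/k}$ by declaring the $du_i/u_i$ orthonormal. Expanding in monomials, we see that
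\begin{equation}\label{e.norms}
|dx|=\min_{y\in K}|x-y|\qquad\text{and}\qquad|\mathcal C\omega|^p\leqslant|\omega|
\end{equation}
for $x\in L_1$ and for closed forms $\omega$. Here $\mathcal C$ is the Cartier operator.

Let $\Omega_0$ be the $k$-space of forms which take values in $k$ on $\Lie(\bar G)$, and let $R=\max_{\omega\in\Omega_0}|\omega|$. Using dual bases, we have
\begin{equation}\label{e.dual}
|\omega|\leqslant R\max_{\xi\in\Lie(\bar G)}|\omega(\xi)|\qquad\text{for all }\omega\in\Omega_{L_1/k}.
\end{equation}
A non-zero $\xi\in\Lie(\bar U)$ kills all characters, so $|\xi(u_i)|<|u_i|$ by \eqref{e.small}. Since $\omega(\xi)=1$ for some $\omega\in\Omega_0$, it follows that $R>1$.

For $x\in L$ put $\Delta(x)=\|\rho(x)-x\otimes1\|$. Then $\Delta(x)\leqslant|x|$ and $\Delta(x^p)\leqslant\Delta(x)^p$. We claim that if $x^{p^j}\in K$ with $j\geqslant1$, then there is a $y\in K$ with
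\begin{equation}\label{e.approx}
|x-y|\leqslant c_j\Delta(x),\qquad\text{where }c_j=R^{1+1/p+\dots+1/p^{j-1}}<R^{p/(p-1)}.
\end{equation}
For $j=1$ this follows from \eqref{e.norms} and \eqref{e.dual}. For $j>1$, induction applied to $x^p$ gives $x_1\in L_1$ with $|x-x_1|\leqslant c_{j-1}^{1/p}\Delta(x)$. Then $\Delta(x_1)\leqslant c_{j-1}^{1/p}\Delta(x)$, and we apply the case $j=1$ to $x_1$.

\smallskip
\emph{Step 3. Witt vectors.}

The group $\WW_n$ of Witt vectors of length $n$ carries the closed translation-invariant form
\[ \kappa_n(w)=\sum_{i=0}^{n-1}w_i^{p^{n-1-i}-1}dw_i, \]
which equals $dw_{n-1}$ at the origin. Take $n$ so large that $\Hom(U,\WW_n)$ is the whole Dieudonn\'e module of $U$. For a homomorphism $a\colon\bar U\to\WW_n$ there is a $w\in\WW_n(L_1)$ with $\rho(w)=w+a$, because $H^1(K,\WW_n)=0$. The form $\omega_a=\kappa_n(w)$ satisfies $\omega_a(\xi)=\xi(a_{n-1})\in k$. So it lies in $\Omega_0$ and depends only on $a$.

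The group $\bar U$ embeds in a power of $\WW_n$, and any coordinate can be shifted into the last position. Hence $\Omega_0$ is spanned by the $\omega_a$ together with the logarithmic differentials of eigenfunctions for the characters of $\bar G$. The latter have norm $\leqslant1$. We may therefore fix $a$ with $|\omega_a|=R$.

By \eqref{e.dieudonne}, $a\colon U\to\WW_n$ is the truncation of a homomorphism $b\colon U\to\WW_{n+1}$. Choose $w\in\WW_{n+1}(L)$ with $\rho(w)=w+b$. Then $w_0,\dots,w_{n-1}\in L_1$. Since $a$ is killed by Frobenius, $\rho(w_n^p)=w_n^p+b_n^p$, so $\Delta(w_n^p)\leqslant1$. By \eqref{e.approx} we can write $w_n=y+z$ with $y\in L_1$ and $|z|<R^{1/(p-1)}$. Put
\[ w'=(w_0,\dots,w_{n-1},y)\in\WW_{n+1}(L_1),\qquad\omega=\kappa_{n+1}(w'). \]
The last coordinate of the Witt vector $\rho(w')-w'$ is $b_n-(\rho(z)-z)$, which has norm $<R^{1/(p-1)}$. By invariance of $\kappa_{n+1}$, applying $\xi\in\Lie(\bar G)$ to this coordinate gives $\omega(\xi)$. So \eqref{e.dual} yields
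\[ |\omega|<R^{p/(p-1)}\leqslant R^p. \]
On the other hand $\mathcal C\omega=\omega_a$, so $|\omega|\geqslant R^p$ by \eqref{e.norms}. This is the desired contradiction. \qed

\section{An application}\label{s.application}

The group $(\ZZ/p\ZZ)^n$ shows that in characteristic $p$ the essential dimension at $p$ is not additive in direct products. We now show that this failure is confined to the term $\varepsilon$.

\begin{corollary}\label{c.product}
Let $G,G_1,\dots,G_n$ be algebraic groups over a field $F$ of characteristic $p>0$.

{\rm (a)} $\ed_F(G_1\times\dots\times G_n;p)$ is equal to $\sum e(G_i)$ or to $1+\sum e(G_i)$.

{\rm (b)} $e(G)=\lim_{n\to\infty}\ed_F(G^n;p)/n$. In particular, this limit is an integer, and $e(G)$ depends only on $G$.

{\rm (c)} $\ed_F(G\times\alpha_p;p)=e(G)+1$.
\end{corollary}

\begin{proof}
For $i=1,2$, choose $G_i\subset\GL(W_i)$ and a minimal substack $\cX_i$, of relative dimension $d_i$. Some reduced irreducible component of $\cX_1\times\cX_2$ has non-zero class modulo $p$ in $\Fl(W_1\oplus W_2)$. We claim that it is a minimal substack for $G_1\times G_2$.

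By \eqref{e.sum} there is a minimal substack with $X\subset\Fl(W_1)\times\Fl(W_2)$. Choose products of tautological line bundles $L_1,\dots,L_a$ on the first factor and $M_1,\dots,M_b$ on the second, with $a+b=\dim(X)$, whose intersection number on $X$ is prime to $p$. On $[X/G_1]$ the $M_j$ are pulled back from the scheme $\Fl(W_2)$, so they are generically trivial on every integral closed substack. As in Section~\ref{s.cycles}, the product of their first Chern classes is represented by a combination of integral closed substacks of $[X/G_1]$ of relative dimension $a$. One of these is indivisible, so $a\geqslant d_1$ by Lemma~\ref{l.cycles}. By symmetry $b\geqslant d_2$, and the claim follows.

The generic stabilizer of our component is the product of those of $\cX_1$ and $\cX_2$. So $e(G_1\times G_2)=e(G_1)+e(G_2)$ for these choices. Theorem~\ref{t.main} now gives (a), and (b) follows from (a).

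For (c), the minimal substack for $\alpha_p$ can be taken to be a fixed flag, and $e(\alpha_p)=1$. The groups occurring in \eqref{e.fibers} for $G\times\alpha_p$ then have the form $U'\times\alpha_p$. Lemma~\ref{l.unipotent} with $A=\alpha_p$ shows that $\varepsilon(G\times\alpha_p)=0$.
\end{proof}

\begin{thebibliography}{LMMR13}

\bibitem[Ba26]{baek}
S.~Baek, \emph{Essential dimension of simple algebras in characteristic $p$}, arXiv:2612.02046.

\bibitem[DG70]{dg}
M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques. Tome I}, Masson, Paris; North-Holland, Amsterdam, 1970.

\bibitem[DR15]{dr}
A.~Duncan and Z.~Reichstein, \emph{Versality of algebraic group actions and rational points on twisted varieties}, J. Algebraic Geom. {\bf 24} (2015), 499--530.

\bibitem[Ja03]{jarden}
M.~Jarden, \emph{On ample fields}, Arch. Math. (Basel) {\bf 80} (2003), 475--477.

\bibitem[KM06]{km-can}
N.~A.~Karpenko and A.~S.~Merkurjev, \emph{Canonical $p$-dimension of algebraic groups}, Adv. Math. {\bf 205} (2006), 410--433.

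\bibitem[KM08]{km}
N.~A.~Karpenko and A.~S.~Merkurjev, \emph{Essential dimension of finite $p$-groups}, Invent. Math. {\bf 172} (2008), 491--508.

\bibitem[KS00]{ks}
J.~Koll\'ar and E.~Szab\'o, appendix to Z.~Reichstein and B.~Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, Canad. J. Math. {\bf 52} (2000), 1018--1056.

\bibitem[LMMR13]{lmmr}
R.~L\"otscher, M.~MacDonald, A.~Meyer and Z.~Reichstein, \emph{Essential $p$-dimension of algebraic groups whose connected component is a torus}, Algebra Number Theory {\bf 7} (2013), 1817--1840.

\bibitem[Me13]{merkurjev}
A.~S.~Merkurjev, \emph{Essential dimension: a survey}, Transform. Groups {\bf 18} (2013), 415--481.

\bibitem[MR09]{mr}
A.~Meyer and Z.~Reichstein, \emph{The essential dimension of the normalizer of a maximal torus in the projective linear group}, Algebra Number Theory {\bf 3} (2009), 467--487.

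\bibitem[Po96]{pop}
F.~Pop, \emph{Embedding problems over large fields}, Ann. of Math. (2) {\bf 144} (1996), 1--34.

\bibitem[RS20]{rs-tori}
Z.~Reichstein and F.~Scavia, \emph{On the essential dimension of an algebraic group whose connected component is a torus}, arXiv:2003.11592.

\bibitem[RS22]{rs-spec}
Z.~Reichstein and F.~Scavia, \emph{The behavior of essential dimension under specialization}, \'Epijournal G\'eom. Alg\'ebrique {\bf 6} (2022).

\bibitem[RV18]{rv}
Z.~Reichstein and A.~Vistoli, \emph{Essential dimension of finite groups in prime characteristic}, C. R. Math. Acad. Sci. Paris {\bf 356} (2018), 463--467.

\bibitem[Sh26]{shukla}
A.~Shukla, \emph{The finite-degree profile of essential dimension II: cyclic $p$-groups in characteristic $p$}, arXiv:2610.09298.

\bibitem[SP]{stacks}
The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[TV13]{tv}
D.~Tossici and A.~Vistoli, \emph{On the essential dimension of infinitesimal group schemes}, Amer. J. Math. {\bf 135} (2013), 103--114.

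\bibitem[Ya26]{yang}
T.~Yang, \emph{Essential dimension and faithful rank of finite $p$-gerbes}, arXiv:2609.01932.

\end{thebibliography}
\end{document}
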